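\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\mo{\mathcal{O}}
\newcommand\mn{\mathcal{N}}
\newcommand\mv{\mathcal{V}}
\newcommand\me{\mathcal{E}}
\newcommand\mk{\mathcal{K}}
\newcommand\mb{\mathcal{B}}
\newcommand\SU{\operatorname{SU}}
\newcommand\SL{\operatorname{SL}}
\newcommand\PU{\operatorname{PU}}
\newcommand\PGL{\operatorname{PGL}}
\newcommand\UU{\operatorname{U}}
\newcommand\tensor{\otimes}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}

\begin{document}
\title[Arithmetic monodromy]{Arithmetic monodromy of the Hitchin/WZW connection}
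\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Fix a compact Riemann surface $X$ of genus $g\geq 0$, distinct points $p_0,\dots,p_n$ on it, and a level $k$. The weights of $\SL_2$ at this level are the integers $0,\dots,k$. Attach a weight $\lambda$ to $p_0$ and the weight $1$ to the other points, with $n+\lambda$ even. Let $V$ be the resulting space of rank two parabolic theta functions, or equivalently of conformal blocks.

When the pointed curve moves, the spaces $V$ carry a projectively flat connection. It can be constructed following Hitchin \cite{H} or following Tsuchiya--Ueno--Yamada \cite{TUY}, with the same result \cite{L,BMW}. Its monodromy is a projective unitary representation on $V$ of the group of mapping classes that fix $p_0$ and permute the other points. If $k$ is even and $n>0$, the $2$-torsion points of the Jacobian split $V$ into $4^g$ eigenspaces $V_\chi$, which the monodromy permutes transitively (Section \ref{eigen}). Let
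$$\Gamma_\chi\subset \PGL(V_\chi)$$
be the image of the stabilizer of $V_\chi$. For $g=0$ there is one summand, and $\Gamma_\chi$ is the projective image of the unitary Jones representation of the braid group $B_n$.

Our main result determines these groups up to finite index, for all levels in an arithmetic progression. Put $M=\operatorname{lcm}(1,2,\dots,4006)$.

\begin{theorem}\label{main}
Suppose that $M$ divides $k+2$, and let $K=\Q(e^{2\pi i/(k+2)})$. There is an integer $n_0$, depending only on $k$, such that the following holds for all $g$, all $\lambda$ and all $n\geq n_0$. The Hermitian space $V_\chi$ is defined over $K$, and $\Gamma_\chi$ is an arithmetic subgroup of its projective unitary group. In particular $\Gamma_\chi$ is a cocompact irreducible lattice of higher rank in a product of groups $\PU(p,q)$.
\end{theorem}

It is not even necessary to move the curve.

\begin{corollary}\label{onepoint}
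In the setting of Theorem \ref{main}, keep $X$ and all the points other than $p_1$ fixed. The loops of $p_1$ that preserve $V_\chi$ give a subgroup of finite index in $\Gamma_\chi$.
\end{corollary}

Belkale \cite{Be} proved that strange duality is projectively flat, so that its two sides have the same monodromy group. This leaves the problem of saying what the group is. It is usually infinite \cite{Mas,LPS}. In many cases it is known to be dense in the unitary group \cite{FLW,DGS} and to be contained in an arithmetic group \cite{GM}. Whether it has finite index there, or is thin, is an open problem discussed by Funar and Pitsch \cite{FP}.

The infinite arithmetic examples that we know of in the literature have small dimension and are lattices of real rank one \cite{DM,Mc,DE}. The closest general result is Venkataramana's theorem \cite{V} that the Burau representation at a $d$-th root of unity is arithmetic when there are more than $2d$ strands. Those representations lie outside the range of conformal blocks, and the proof rests on unipotent elements. The groups $\Gamma_\chi$ are unitary, so they have no unipotent elements other than the identity, and a different method is needed.

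By the genus zero form of strange duality \cite{NT}, the case $g=0$ of Theorem \ref{main} also applies to $\SL_k$ at level two.

\subsection{Formulations of the main statements}
Put $\kappa=k+2$, $A=e^{2\pi i/4\kappa}$, $t=A^{-4}$ and $\eta=-t$. Let $\mo=\Z[t]$ be the ring of integers of $K$. By a \emph{$K$-form} of a Hilbert space we mean one on which the inner product takes values in $K$.

\begin{defi}
Let $\mn$ be a group of unitary operators. A subspace $U$ is \emph{good} for $\mn$ if it has a $K$-form $U_K$ such that $\mn$ contains an arithmetic subgroup of $\SU(U_K)$, acting as the identity on $U^\perp$.
\end{defi}

We will first find a good subspace of dimension ten, and then enlarge it. The first step uses an auxiliary group. Put
$$\theta=\frac1{1+t},\qquad u=\theta\bar\theta=\frac{t}{(1+t)^2},\qquad v=1-u.$$
Let $L_N$ be the free $\mo$-module with orthogonal basis $c_1,b_1,\dots,c_N,b_N$, where $\ip{c_i}{c_i}=1$ and $\ip{b_i}{b_i}=v$. For a unit vector $z$ let
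$$s_z(x)=x+(\eta-1)\ip{x}{z}z$$
be the complex reflection along $z$. The reflections $s_{c_1}$ and $s_{\theta c_1+b_1}$ define the Burau representation of $B_3$ on $L_1$. Let $H_N\subset \UU(L_N)$ be generated by
\begin{itemize}
\item these two reflections,
\item the permutations of the $c_i$ and, independently, those of the $b_i$,
\item the diagonal matrices whose entries are $\kappa$-th roots of unity.
\end{itemize}

Write $V(a_1,\dots,a_r;c)$ for the conformal blocks of a disc with marked points of weights $a_i$ and boundary weight $c$. Put $m=2003$, which is prime, and $\nu=m-1$.

\begin{proposition}\label{one}
Let $N\geq1$, and let $n\geq m+1+6N$ be even. Let $G$ be the group of braids on $n+1$ strands whose last strand returns to its place, acting on $\mv=\bigoplus_c V(1^n,c;\nu)$. There is an isometric embedding of $L_N\tensor\C$ in the summand $c=0$ with the following properties.
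\begin{enumerate}
\item Every element of $H_N$ is, up to a scalar, the restriction of an element of $G$ that preserves $L_N\tensor \C$.
\item Some $W\in[G,G]$ acts on $L_1\tensor\C$ as a non-scalar element of $[H_1,H_1]$, and as the identity on the orthogonal complement of this plane in $\mv$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{two}
For large $N$, the group $H_N$ contains a subgroup of finite index of $\UU(L_5)$.
\end{proposition}

We have no control over what the braids in (1) do outside $L_N\tensor\C$. This does not matter, because we use them only to conjugate $W$. The conjugates make $L_5\tensor\C$ good. To enlarge it we use a general fact.

\begin{proposition}\label{three}
Let $\mn$ be a group of unitary operators on a finite dimensional Hilbert space, preserving a $K$-form of a subspace $V'$. Let $U$ be maximal among the good subspaces of $V'$. Assume that at some place $U_K$ has signature $(p,q)$ with $p,q\geq5$. If a unitary operator $\gamma$ normalizes $\mn$, then $\gamma U=U$ or $\gamma U\perp U$. If moreover the eigenvalues of $\gamma$ lie in $\{1,\eta\}$, then $\gamma U=U$.
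\end{proposition}

These three propositions give the following statement in genus zero (Section \ref{zero}). Theorem \ref{main} is deduced from it in Section \ref{higher}.

\begin{proposition}\label{four}
For all large even $n$, the space $V(1^n;0)$ is good for the group of braids in $B_n$ that act trivially on every $V(1^n;c)$ with $c>0$.
\end{proposition}

\subsection{Proofs of the propositions}
The starting point for Proposition \ref{one} is an explicit braid with a vanishing entry in its Burau matrix (Lemma \ref{kill}). With it we can perform a given braid on one group of points \emph{conditionally} on the total weight of another group. The identities involved are exact. They are assembled as in reversible computation, and conditions are combined by commutators as in Barrington's theorem \cite{Ba}. The divisibility of $\kappa$ by all small integers is needed to start the construction of $W$ (Lemma \ref{select}).

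Proposition \ref{two} is an integral version of two ideas from quantum algorithms, linear combination of unitaries and amplitude amplification (see \cite{BCCKS}). Bernstein polynomials make the first one exact over $\mo$, and the braid relation supplies the second.

Proposition \ref{three} is proved in the Appendix by Gaussian elimination. Each step of the elimination is made possible by strong approximation on a quadric, in the manner of Kneser \cite{Kn}. It takes the place of the inductive step in \cite{V}.

We have not tried to make $M$ small. The method needs many marked points, and it says nothing about the following question.
\begin{question}
Is the monodromy arithmetic or thin when $k+2$ is a large prime, or when there are no marked points?
\end{question}

\subsection{Notation and assumptions}\label{ass}
We assume throughout that $M$ divides $\kappa$. Then $\eta$ generates the group $\mu_\kappa$ of $\kappa$-th roots of unity. The numbers $1-t$, $1-t^2$ and $1-t^3$ are units, and hence so are $\theta$, $u$ and $v$. Let $F$ be the maximal real subfield of $K$. At an embedding with $t\mapsto e^{i\phi}$, $|\phi|<\pi$, the number $v$ is positive exactly when $|\phi|<2\pi/3$. So $L_N$ has signature $(N,N)$ at some place.

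The monodromy of the connection is the Witten--Reshetikhin--Turaev representation \cite{TK,AU}. We compute in its skein model \cite{BHMV} with parameter $A$, where weights are called \emph{colors} and the Hermitian form is definite. The usual conventions differ by Galois conjugation and by signs that are scalar on each $V_\chi$, and this does not affect Theorem \ref{main}. We use the following standard facts.
\begin{enumerate}
\item[(F1)] Cutting along a curve decomposes the space orthogonally according to the color of the curve. The space $V(a,b;c)$ is a line if $|a-b|\leq c\leq\min(a+b,2k-a-b)$ and $a+b+c$ is even. Otherwise it is zero.
\item[(F2)] The Dehn twist along a curve of color $c$ acts by $(-1)^cA^{c(c+2)}$. So the eigenvalues for $c-1$ and $c+1$ have ratio $t^{c+1}$.
\item[(F3)] We divide the half twist $\sigma$ of two points of color $1$ by $A$. It then acts by $1$ where the pair has color $2$, and by $\eta$ where it has color $0$. The representation of $B_n$ on $V(1^n;c)$ is irreducible \cite{W}. It factors through the Hecke algebra over $\mo$, and preserves a $K$-form and an $\mo$-lattice in it.
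\end{enumerate}

We also use three theorems about $\mathbf G=\SU(U_K)$, viewed as a group over $F$.
\begin{enumerate}
\item[(A1)] If $U_K$ is indefinite at a place $v_0$, then $\mathbf G$ has strong approximation away from $v_0$, and its arithmetic subgroups are Zariski dense \cite{PlR}.
\item[(A2)] If $U_K$ has signature $(p,q)$ with $p,q\geq2$ at some place, then a non-central normal subgroup of an arithmetic subgroup has finite index \cite{Mar}.
\item[(A3)] Under the same assumption, every arithmetic subgroup contains a congruence subgroup. This combines the centrality of the congruence kernel (Rapinchuk, Tomanov) with the triviality of the metaplectic kernel (Prasad--Rapinchuk); see \cite{PR}.
\end{enumerate}
Suppose that $\mn$ preserves a $K$-form $V_K$, and that $U\subset V_K\tensor\C$ is good and indefinite at some place. Then $U$ is spanned by the images of operators $\gamma-1$ with $\gamma\in\mn$, so $U\cap V_K$ is a $K$-form of $U$. By Schur's lemma it is a scalar multiple of $U_K$. We will always take $U_K=U\cap V_K$.

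\section{Aligned vectors and the Gassner representation}
\subsection{Aligned vectors}
In this section and the next we work in a disc with boundary color $\nu$. A \emph{cluster} is a subdisc together with the marked points in it. Divide all the points into disjoint clusters $C_1,\dots,C_r$, called \emph{parts}. By (F1) the space of the disc is the sum of the spaces
$$V(C_1;a_1)\tensor\dots\tensor V(C_r;a_r)\tensor V(a_1,\dots,a_r;\nu).$$
A vector is \emph{aligned} if it involves only summands with $a_1+\dots+a_r=\nu$. The last factor is then a line. This has the following consequences for aligned vectors.
\begin{itemize}
\item A braid that moves the parts as cables carries their states along, and multiplies each summand by a scalar.
\item Any cluster made up of whole parts has as its color the sum of their colors. So it can itself be used as a part.
\item The full twist of two parts of colors $a$ and $b$ about each other acts by $A^{2ab}$.
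\end{itemize}
A \emph{spare point} is a part consisting of one point of color $1$.

A cluster $C$ of $j$ points of color $1$ has \emph{defect} $d$ if its color is $j-2d$. We write $E(C)=V(C;j-2)$ for the space of defect one.

\subsection{Letters}
Let $a_1,\dots,a_r$ be positive, with sum $a\leq k$. The action of braids on $V(a_1,\dots,a_r;a-2)$ is the reduced Gassner representation, as one reads off from the $R$-matrix on the second highest weight space. We use it in the following form. To a tuple of complex \emph{letters} $(x_1,\dots,x_r)$ attach the affine maps
$$f_i(z)=x_i+t^{a_i}(z-x_i).$$
Then $V(a_1,\dots,a_r;a-2)$ is the space of tuples for which $f_1\circ\dots\circ f_r$ fixes $0$. Up to a scalar, an elementary braid acts by the Hurwitz move $(f,g)\mapsto(fgf^{-1},f)$. A set of consecutive strands has color two less than the sum of its colors exactly when all the other letters vanish.

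Using the move or its inverse, we can \emph{carry} a strand past its neighbor, in either direction, without changing its own letter. If that letter is $0$, the letter of the neighbor is multiplied by a power of $t$.

\begin{lemma}\label{kill}
Let $a\in\{1,2,3\}$. There is a braid on $75$ strands of color $a$ that takes the first strand to the last position, and takes $(1,0,\dots,0)$ to a tuple whose last letter is $0$.
\end{lemma}
\begin{proof}
Put $s=t^a$. The full twist of two adjacent strands conjugates $f$ and $g$ by $fg$. If the letters are $x$ and $y$, then $fg$ has multiplier $s^2$ and fixed point $(x+sy)/(1+s)$. So for each $\xi\in\langle s^2\rangle$ some power $G_\xi$ of this twist acts by
$$(x,y)\longmapsto\Bigl(\frac{(1+\xi s)x+s(1-\xi)y}{1+s},\ \frac{(1-\xi)x+(s+\xi)y}{1+s}\Bigr).$$
Put $\alpha_\xi=(1+\xi s)/(1+s)$. The group $\langle s^2\rangle$ contains a primitive sixth root of unity $\omega$, and $1-\omega=\omega^{-1}$. Write $G_\omega(x,y)=(\alpha x+\beta' y,\ \beta x+\delta y)$. Then $\beta\beta'=s\omega^{-2}/(1+s)^2$. Hence
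\begin{equation}\label{fourterms}
1+\beta\beta'(\mu_1+\mu_2+\mu_3+\mu_4)=0,\qquad (\mu_1,\dots,\mu_4)=-\omega^2(s,1,1,s^{-1}),
\end{equation}
and all the $\mu_i$ lie in $\langle s\rangle$.

We keep the strands in the order: active letters, discarded letters, unused zeros. We can \emph{insert} an unused zero to the right of an active letter by carrying it there. This multiplies the active letters that it passes by $s^{-1}$. We can \emph{discard} an active letter by carrying the later active letters across it, which does not change them. By inserting a zero, applying $G_\xi$ and discarding the second letter, we multiply a chosen letter by $\alpha_\xi$ and the later ones by $s^{-1}$.

Suppose that there are five active letters $x_0,\dots,x_4$. Doing this once to each of them, with the same $\xi$, multiplies $x_j$ by $\alpha_\xi s^{-j}$. Call this a round. For one letter we may use $\xi'=\xi^{-1}s^{-2}$ in place of $\xi$. Since $\alpha_{\xi'}=\alpha_\xi/\xi s$, that letter acquires an extra factor, which can be any element of $s\langle s^2\rangle$. So in ten rounds we can multiply the five letters by any prescribed elements of $\langle s\rangle$, up to a common factor. This uses $50$ zeros.

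Start with the single active letter $1$. Four times, insert a zero to the right of the first letter and apply $G_\omega$. Up to powers of $s$ we now have $x_0=\alpha^4$ and $x_i=\beta\alpha^{4-i}$ for $1\leq i\leq 4$. Multiply $x_i$ by $\alpha^{2i}$, using $20$ zeros in all. After ten rounds we can arrange that, up to a common factor,
$$x_0=\alpha^4,\qquad x_i=\beta\alpha^{4+i}\mu_i .$$
Now, four times, apply $G_\omega$ to the first two letters and discard the second. The first letter becomes
$$\alpha^4x_0+\beta'\sum_{i=1}^4\alpha^{4-i}x_i=\alpha^8\Bigl(1+\beta\beta'\sum_i\mu_i\Bigr),$$
which is zero by \eqref{fourterms}. We have used $74$ zeros. Finally carry the first strand to the last position.
\end{proof}

\subsection{Extracting a cluster}
\begin{lemma}\label{extract}
Let $a\in\{1,2,3\}$. Suppose that a part $B$ is divided into two clusters $B'$ and $X$, and that there are $74a$ spare points. There is a braid of $B$ and these points, in which $X$ moves as a cable, with the following property. Applied to an aligned vector, it produces an aligned vector having $X$ as a part, in each of these cases:
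\begin{enumerate}
\item[(i)] the color of $B$ is the sum of the colors of $B'$ and $X$;
\item[(ii)] the color of $B$ is two less than this sum, and $X$ has color $a$.
\end{enumerate}
The other parts are not affected.
\end{lemma}
\begin{proof}
Group the spare points into $74$ cables of $a$ points each. Order the clusters as $B'$, $X$, cables, and apply the braid of Lemma \ref{kill} to $X$ and the cables. In case (i) all these clusters are aligned from the start. In case (ii) the letters are $(*,*,0,\dots,0)$, so $X$ ends in the last position with letter $0$. The union of $B'$ and the cables then has color two less than the sum of its colors, and is aligned with $X$.
\end{proof}

We call this \emph{extracting} $X$. It does not change the color of $X$ or the state inside $X$.

\begin{lemma}\label{moveout}
Let $C$ and $C'$ be adjacent clusters of $j\leq 4$ and $74j$ points of color $1$. There is a pure braid $g$ of $C\cup C'$ with $gE(C)\subset E(C')$, inside $E(C\cup C')$.
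\end{lemma}
\begin{proof}
Apply Lemma \ref{kill} to each strand of $C$ in turn, starting from the right, after carrying $74$ unused zeros next to it. All strands of $C$ then have letter $0$. Carry them back to their places. Make the braid pure by composing with a braid of $C'$.
\end{proof}

\section{Conditional braids}
\subsection{Controls}
A \emph{control} is a part whose color takes one of two values $a$ and $a+2$. One of the two, chosen freely, is called \emph{on}, and the other \emph{off}.

\begin{lemma}\label{control}
Consider aligned vectors whose parts include one or two controls, $740$ spare points, and a cluster $C$ of at most four points of color $1$ with defect at most one. Let $\beta$ be a braid of $C$. There is a braid that acts on these vectors, up to one overall scalar, as $\beta$ where all the controls are on, and as the identity elsewhere.
\end{lemma}
\begin{proof}
Let $X$ be a control. Let $T$ be a part made of points of color $1$, with defect at most one, and let $g$ be a \emph{pure} braid of $T$. We claim that, with $148$ spare points, we can find a braid $\hat g$ that acts as the identity where $X$ is on, and as a scalar multiple of $g$ where $X$ is off.

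Conjugating by braids of $T$ and taking products, we reduce to $g=\sigma^{\pm2}$, where $\sigma$ is the half twist of the last pair $Y$ of $T$. The color of $Y$ is $0$ or $2$. Since the defect of $T$ is at most one, Lemma \ref{extract} with $a=2$ extracts $Y$ in all cases. Now twist $X$ and $Y$ once about each other, and undo the extraction. If $X$ has color $x$, the effect is to multiply by $1$ where $Y$ has color $0$, and by $t^{-x}$ where $Y$ has color $2$. This operator is $t^{-x}Z^x$, where $Z$ acts by $t$ if $Y$ has color $0$ and by $1$ otherwise. Since $\eta$ generates $\mu_\kappa$, the operator $Z$ is a power of $\sigma$. Also $Z^2=\sigma^2$. So we can divide by $t^{-x_0}Z^{x_0}$, where $x_0$ is the on value. The result is the identity where $X$ is on, and $(t^{-2}\sigma^2)^{\pm1}$ where $X$ is off. This proves the claim.

For the $i$-th control take a separate cluster $C_i'$ of at most $296$ spare points. Apply the claim to $T=C\cup C_i'$ and to the braid $g_i$ of Lemma \ref{moveout}. Put
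$$\Phi_0=\beta,\qquad \Phi_i=\hat g_i^{-1}\Phi_{i-1}\hat g_i .$$
Where the $i$-th control is on, $\Phi_i$ acts as $\Phi_{i-1}$. Where it is off, $\hat g_i$ leaves $C$ as a part of defect zero. There $\beta$ acts as the identity, hence so does $\Phi_{i-1}$, and hence so does $\Phi_i$.
\end{proof}

\subsection{Selecting a color}
Lemma \ref{control} says nothing about vectors that are not aligned. The next lemma is what allows us to ignore them.

Let $X$ be a cluster, and let $y$, $y'$ be two points of color $1$ outside it. Let $G_0$ be generated by the loop $\tau$ of $y$ around $X$ and the half twist $\sigma$ of $y$ and $y'$. By (F1), $G_0$ acts through the spaces $V(c,1,1;c')$. These have dimension at most one unless $c=c'>0$.

\begin{lemma}\label{select}
Let $1\leq a\leq\nu$. There is a $w\in[G_0,G_0]$ that is non-scalar on $V(a,1,1;a)$, and trivial on $V(c,1,1;c)$ whenever $c<2m$ and $c+1$ does not divide $a+1$.
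\end{lemma}
\begin{proof}
On the plane $V(a,1,1;a)$, the elements $\tau$ and $\sigma$ give two rotations of order greater than $5$ with different axes. So $G_0$ is dense in $\PU(2)$. Every normal subgroup that is not scalar on this plane is therefore dense as well, and so is the commutator of two such subgroups.

For $c$ as in the statement, $c+1$ divides $\kappa$. Let $N_c$ be the normal closure of $\tau^{\kappa/(c+1)}$ in $G_0$. By (F2) it is scalar on $V(c,1,1;c)$ and not scalar on $V(a,1,1;a)$. Thus $[N_c,G_0]$ is trivial on the first space and has dense projective image on the second. Choose $w$ in an iterated commutator of these finitely many normal subgroups.
\end{proof}

\subsection{Construction of $W$}\label{pin}
We now work in the space $\mv$ of Proposition \ref{one}. Let $R$ be a cluster containing the last point and all but $m$ of the others. Its color is odd, and at most $\nu+m=2m-1$. Apply Lemma \ref{select} with $X=R$ and $a=1$. The resulting $w$ is the identity except where both $R$ and $R\cup y\cup y'$ have color $1$. Since $1+(m-2)=\nu$, in that case $R\cup y\cup y'$ is aligned with the remaining $m-2$ points.

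Extract $R$ from $R\cup y\cup y'$. Exchange $R$ with a spare point $y''$, and undo the extraction with $y''$ in place of $R$. Put $C=y\cup y'\cup y''$. The conjugate $W_0$ of $w$ by this braid is the identity on the orthogonal complement of
$$S_0=E(C)\tensor V(R;1),$$
the space on which $C$ and $R$ have color $1$ and are aligned with $m-3=2000$ spare points. Here and below we sum over the color of the last point. On $S_0$ the element $W_0$ acts as $w_0\tensor1$, where $w_0$ is non-scalar and lies in the image of $[B_3,B_3]$.

It remains to cut the second factor down to a line. Remove the points of $R$ one at a time, to obtain clusters $R=R_0\supset R_1\supset\dots\supset R_l$. Here $l=n-m$, and $R_l$ contains only the last point. Prescribe for them the colors
\begin{equation}\label{path}
(a_0,\dots,a_l)=(1,\,0,\ \underbrace{1,0,1,2,1,0}_{N\text{ times}},\ 1,0,\ \dots,\ 1,0).
\end{equation}
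Let $S_j\cong E(C)\tensor V(R_j;a_j)$ be the subspace of $S_0$ on which $R_0,\dots,R_j$ have the prescribed colors. We construct elements $W_j$ that are the identity on $S_j^\perp$ and act on $S_j$ as $w_j\tensor 1$, with $w_j$ non-scalar and in the image of $[B_3,B_3]$.

If $a_j=0$, then $S_{j+1}=S_j$ and there is nothing to do. Otherwise $R_{j+1}$ has color $a_j\pm1$ on $S_j$. Let $i<j$ be the last index with $a_i=0$, or let $i=0$ if $j=0$. On $S_j$ we can take $R_i$ as a part. Now make parts of $R_{i+1},\dots,R_{j+1}$ in turn. At a step where the prescribed color goes down, this requires nothing. At a step where it goes up, use Lemma \ref{extract}(ii). At the last step use Lemma \ref{extract} with $a=a_j+1$; its two cases cover the two possible colors of $R_{j+1}$. These extractions take at most $444$ spare points.

Now $R_{j+1}$ is a control, and we declare $a_{j+1}$ to be on. Choose $\beta\in B_3$ such that $[w_j,\beta]$ is non-scalar. Apply Lemma \ref{control} and undo the extractions. We obtain a braid $\Phi$ that preserves $S_j$. Up to a scalar it acts as $\beta\tensor1$ on $S_{j+1}$, and as the identity on the orthogonal complement of $S_{j+1}$ in $S_j$. Being unitary, $\Phi$ also preserves $S_j^\perp$, where $W_j$ is trivial. So $W_{j+1}=[W_j,\Phi]$ has the required form.

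The final space $S_l\cong E(C)$ is a plane. It lies in the summand $c=0$, because $a_l=0$.

\subsection{Proof of Proposition \ref{one}}
Each of the $N$ groups of six steps in \eqref{path} defines a cluster $z_1,\dots,z_6$ of color $0$, which we call a \emph{register}. The pair $z_1z_2$ has color $0$, the pair $z_3z_4$ has color $2$, and $z_1\dots z_5$ has color $1$. Call this state of the register $|0\rangle$. Let $|1\rangle$ be the orthogonal state obtained by moving the pair of color $0$ past the other pair.

Let $e_i$ be the state in which the $i$-th register is $|1\rangle$, the others are $|0\rangle$, and the rest of $R$ is as in $S_l$. Identify $E(C)$ with the Burau representation $L_1\tensor\C$, with basis $c,b$. The first pair of $C$ has color $0$ on $c$ and color $2$ on $b$. Embed $L_N$ by
$$c_i=c\tensor e_i,\qquad b_i=b\tensor e_i .$$
Conjugating $W_l$ by the exchange of the two pairs in the first register gives the element $W$ in (2).

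To prove (1), we realize the generators of $H_N$. Extract $z_1\dots z_5$ from a register, and then $z_1\dots z_4$ from that cluster. This uses $222$ spare points. The cluster $z_1\dots z_4$ is now a part of defect one, so it can be acted on as in Lemma \ref{control}. On the span of $|0\rangle$ and $|1\rangle$ its two pairs are aligned, so $z_1z_2$ can also serve as a control. All extractions are undone after use.

\emph{Reflections.} Apply a braid of $C$ on the condition that the first register is $|1\rangle$. This acts on $L_1$ by the Burau representation and fixes the other basis vectors.

\emph{Permutations.} Exchanging two registers permutes the $c_i$ and the $b_i$ simultaneously. So it suffices to exchange the states of registers $i$ and $j$ on the condition that $C$ is in the state $c$. Extract the first pair of $C$, using $148$ spare points, so that it becomes a control.

There is a braid of $z_1,\dots,z_4$ that interchanges $|0\rangle$ and $|1\rangle$ exactly. Indeed the exchange of the two pairs does so up to a power of $t$, and $\sigma_1\sigma_3$ acts on both states by $\eta$. Call this braid the flip. By Lemma \ref{control} we can perform the following three operations:
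\begin{itemize}
\item flip register $i$ if register $j$ is $|1\rangle$;
\item flip register $j$ if register $i$ is $|1\rangle$ and $C$ is in the state $c$;
\item flip register $i$ if register $j$ is $|1\rangle$.
\end{itemize}
Their product is the conditional exchange. We have used $444+148+740<2000$ spare points.

\emph{Diagonal matrices.} The reflection $s_{c_1}$ multiplies $c_1$ by $\eta$. The half twist of $z_3z_4$ in the first register multiplies both $c_1$ and $b_1$ by $\eta$. Together with the permutations, these give all the diagonal generators. \qed

\section{The groups $H_N$}
Put $H=\bigcup_NH_N$. Call a place of $F$ \emph{definite} if $v$ is positive there, or equivalently if $0<u<1$. Not every real place is definite.

By the braid relation, the product $\gamma=s_{c_1}s_{\theta c_1+b_1}$ takes the line of $c_1$ to the line of $\theta c_1+b_1$. Hence the four entries of $\gamma$ on $L_1$ are units, and
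\begin{equation}\label{average}
\gamma^{-1}\operatorname{diag}(x,y)\,\gamma\quad\text{has diagonal entries}\quad ux+vy,\ \ vx+uy .
\end{equation}

\subsection{Matrix coefficients}
Let $\me\subset\mo$ be the set of numbers that occur as the diagonal entry at $c_1$ of some element of $H$, and also as the diagonal entry at $b_1$ of some element of $H$. After conjugating by permutations, such an element involves only one prescribed basis vector of $L_d$, together with basis vectors outside $L_d$ that are used nowhere else. Taking products, we see that every diagonal matrix on $L_d$ with entries in $\me$ is the $L_d$-block of an element of $H$.

Clearly $\me$ contains $0$ and $\mu_\kappa$. By \eqref{average} it is closed under $(x,y)\mapsto ux+vy$. By induction on $r$, it contains every number
\begin{equation}\label{pascal}
\sum_{j=0}^r u^jv^{r-j}z_j,\qquad z_j\text{ a sum of at most }\tbinom rj\text{ elements of }\mu_\kappa .
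\end{equation}

\begin{lemma}\label{ball}
If $x\in\mo$ satisfies $|x|<\cos(\pi/\kappa)$ at every definite place, then $x\in\me$.
\end{lemma}
\begin{proof}
Consider the solutions $(a_\zeta)$ in $\mo_F$ of $x=\sum_{\zeta\in\mu_\kappa}a_\zeta\zeta$. They exist because $\mo=\Z[t]$. They are dense among the real solutions at the definite places, because some real place is omitted. At each definite place $x$ lies inside the convex hull of $\mu_\kappa$. So we may assume that $a_\zeta>0$ and $\sum a_\zeta<1$ at all these places.

Since $u$ is a unit and $u^{-1}=2+t+t^{-1}$, we have $\mo_F=\Z[u]$. Choose $g_\zeta\in\Z[T]$ with $g_\zeta(u)=a_\zeta/uv$. Let $P$ be the minimal polynomial of $u$. Its roots in $[0,1]$ are the values of $u$ at the definite places. Choose smooth functions $\phi_\zeta$ on $[0,1]$ that agree with $g_\zeta$ at these roots and satisfy
\begin{equation}\label{ineq}
\phi_\zeta>0,\qquad T(1-T)\sum_\zeta\phi_\zeta<1 .
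\end{equation}
By changing them very near $0$ and $1$, we can arrange that the continuous functions $(\phi_\zeta-g_\zeta)/P$ take integer values at $0$ and $1$. Such a function is a uniform limit of integer polynomials. Indeed, following Kantorovich, one rounds the coefficients of $T^j(1-T)^{r-j}$ in its Bernstein polynomials. So after adding multiples of $P$, we may assume that the $g_\zeta$ themselves satisfy \eqref{ineq}.

Put $f_\zeta=T(1-T)g_\zeta$ and $f_0=1-\sum f_\zeta$. By Bernstein's theorem, a polynomial that is positive on $[0,1]$ has positive coefficients in the basis $T^j(1-T)^{r-j}$ for all large $r$. So for large $r$ the coefficients of $f_0$ and of the $f_\zeta$ in this basis are non-negative. They are integers, since this is a $\Z$-basis of the integer polynomials of degree at most $r$. For each $j$ they add up to $\binom rj$. Therefore $x=\sum f_\zeta(u)\zeta$ has the form \eqref{pascal}.
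\end{proof}

\subsection{Proof of Proposition \ref{two}}
Apply $\gamma$ to $c_1$ successively in the planes $(c_1,b_1)$, $(c_2,b_1)$, $(c_2,b_2),\dots,(c_5,b_5)$. This gives a vector $y\in H_5c_1$ whose ten coordinates $y_\ell$ are all units.

Since $3$ divides $\kappa$, at every definite place we have
$$|1+t|\geq2\cos\Bigl(\frac\pi3-\frac\pi\kappa\Bigr)>\frac1{\cos(\pi/\kappa)} .$$
Thus $|\theta|<\cos(\pi/\kappa)$ there. Let $p\in\UU(L_5)\,c_1$ be close to $y$ at the definite places. By Lemma \ref{ball} all the numbers $\theta p_\ell/y_\ell$ lie in $\me$. Hence the orbit $Hc_1$ contains a vector
$$z=\theta p+z',\qquad z'\perp L_5 ,$$
and so $s_z\in H$. Let $D\in H$ act by $\eta$ on $L_5$ and by $1$ on its orthogonal complement. Since $u=-\eta/(1-\eta)^2$, we find
$$Ds_z(p)=\eta\bigl(1+(\eta-1)u\bigr)p+(\eta-1)\bar\theta z'=(\eta-1)\bar\theta\, z .$$
Therefore $s_p=(Ds_z)^{-1}s_z(Ds_z)$ lies in $H'=H\cap\UU(L_5)$.

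By (A1) the orbit $\UU(L_5)\,c_1$ is dense in the product of the unit spheres at the definite places. Consider the closure of $H'$ in the corresponding product of compact unitary groups. It contains $s_p$ for all $p$ in an open subset of the product of spheres. It is real algebraic, so it contains $s_p$ for all $p$. Hence it contains the product of the special unitary groups, and acts transitively on the product of spheres.

It follows that $H'$ moves every $p\in\UU(L_5)\,c_1$ close to $y$. So $H'$ contains all the conjugates of $s_{c_1}$ in $\UU(L_5)$. The group $\SU(L_5)$ has finite index in $\UU(L_5)$, and (A2) shows that $H'$ has finite index as well. In particular $H'$ is finitely generated, so it lies in some $H_N$. \qed

\section{Genus zero}\label{zero}
We prove Proposition \ref{four}. Take $N$ as in Proposition \ref{two}, and $n$ as in Proposition \ref{one}. Let $\mn_1$ be the normal closure of $W$ in $G$. It acts trivially on the summands of $\mv$ with $c>0$. The conjugates of $W$ by $H_N\cap\SU(L_5)$ are induced by elements of $\mn_1$. By (A2) they generate an arithmetic group. Thus $L_5\tensor\C$ is good for $\mn_1$.

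Let $U\subset V(1^n;\nu)$ be a maximal good subspace containing it. By Proposition \ref{three} and (F3), $U$ is stable under every half twist. By irreducibility $U=V(1^n;\nu)$.

Now take a disc with $n+\nu$ points of color $1$, and let $X$ be a cluster of $\nu$ of them. Then
$$V(1^{n+\nu};c)=\bigoplus_{c'}V(X;c')\tensor V(1^n,c';c),$$
where $c'$ is even and at most $\nu$. The space $V(X;\nu)$ is a line. The spaces $V(1^n,c';c)$ and $V(1^n,c;c')$ belong to the same marked sphere. On this sphere, the group $G'$ of braids that move $X$ as a cable induces the same mapping classes as $G$, up to central twists. So $[G',G']$ and $[G,G]$ act in the same way, and we can regard $\mn_1$ as a normal subgroup of $G'$. Among the summands with $c'=\nu$ it acts only on the one with $c=0$, and that summand is good for its restriction.

Apply Lemma \ref{select} to $X$ with $a=\nu$. Since $\nu+1=m$ is prime, the resulting element is trivial on all summands with $c'<\nu$. It is non-scalar on the summand $(c',c)=(\nu,0)$. Let $\mn_2$ be its normal closure in $G'$. Then $[\mn_1,\mn_2]$ is trivial on every summand other than $(\nu,0)$. By (A2) this summand is good for it.

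Let $\mn$ be the group in Proposition \ref{four}, for $n+\nu$ strands. It is normal in $B_{n+\nu}$ and contains $[\mn_1,\mn_2]$. By Proposition \ref{three} and (F3) again, a maximal good subspace containing the summand $(\nu,0)$ is all of $V(1^{n+\nu};0)$. \qed

\section{Higher genus}\label{higher}
We return to the setting of Theorem \ref{main}. Choose $n_0$ so large that Proposition \ref{four} applies to $n_1=n-\lambda$ for every $\lambda\leq k$. Let $D\subset X$ be a disc containing $n_1$ of the points $p_1,\dots,p_n$, and put $Y=V(1^{n_1};0)$.

Intersect the group in Proposition \ref{four} with the commutator subgroup of the pure braid group, and call the result $\Lambda$. It is normal in $B_{n_1}$, and $Y$ is good for it by (A2). Let $\mb$ be the braid group of $n$ points on $X-p_0$. Let $\mn$ be the group of operators on $V$ generated by the $\mb$-conjugates of $\Lambda$. The image of $D$ under a mapping class is also its image under an element of $\mb$. So the whole monodromy group normalizes $\mn$.

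\subsection{The summands $V_\chi$}\label{eigen}
Write $X$ as the boundary of a handlebody, with standard meridians $\alpha_i$ and longitudes $\beta_i$ chosen away from a disc containing $D$ and all the marked points. For a simple closed curve $\delta$, let $Z_\delta$ be the operator that inserts $\delta$ with color $k$ (compare \cite{BHMV}).

The color $k$ is invertible. So $Z_\delta^2=1$, and two parallel strands of color $k$ can be reconnected at the cost of a sign. By (F2), changing a crossing between strands of colors $k$ and $c$ gives the sign $(-1)^c$. As $k$ is even, the $Z_\delta$ commute. Up to sign each of them is a product of the $Z_{\alpha_i}$ and $Z_{\beta_i}$.

The $V_\chi$ are the joint eigenspaces of these operators, and mapping classes permute them. Moving $p_1$ around a loop changes the sign of $Z_\delta$ exactly when the loop meets $\delta$ an odd number of times. Hence there are $4^g$ eigenspaces, and $\mb$ permutes them transitively. The $Z_\delta$ commute with $\Lambda$, and therefore with $\mn$.

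\subsection{A good subspace}
\begin{lemma}\label{handle}
For each $i$ there is a normal subgroup $\Lambda_i\subset\Lambda$, for which $Y$ is good, with the following property. For every $y\in\Lambda_i$, some element of $\mn$ acts as $y$ where $\alpha_i$ has color $0$ or $k$, and as the identity elsewhere.
\end{lemma}
\begin{proof}
Cut $X$ along $\alpha_i$, and enlarge $D$ to a disc with two holes, the holes being the two sides of $\alpha_i$. Let $B$ be the braid group of the $n_1$ points in this surface. Let $N$ be the normal closure of $\Lambda$ in $B$. Filling the holes gives a surjection $N\to\Lambda$, with kernel $N'$ say.

The group $B$ acts through the spaces $V(1^{n_1},c,c;e)$. If $c$ is $0$ or $k$, loops around the holes act by scalars, so $N$ acts through $\Lambda$.

Let $0<c<k$. If $V(c,c;e)=0$, then $N$ acts trivially. Otherwise $V(1^{n_1},c,c;e)$ contains $Y$ exactly once, and $\Lambda$ is trivial on $Y^\perp$. By cabling, this space is a summand of $V(1^{n_1+2c};e)$ defined over $K$, so $N$ preserves a $K$-form and a lattice in it. Let $U\supset Y$ be a maximal good subspace for the action of $N$ on it. By Proposition \ref{three}, the $B$-translates of $U$ are pairwise equal or orthogonal, and are stable under all half twists, hence under $N$. Call them \emph{blocks}. The group $N$ acts on each block as an arithmetic group, and trivially on the orthogonal complement of their sum.

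We claim that $N'$ is not scalar on $U$. Let $x\in B$ be the loop of one point around a hole. If $N'$ were scalar on $U$, then $xyx^{-1}$ and $y$ would agree on $U$ for all $y\in[\Lambda,\Lambda]$. The images of the operators $y-1$ span $Y$. So $x$ would preserve $Y$, and it would be scalar there by Schur's lemma. But take a vector of $Y$ in which the moving point and its neighbor form a pair of color $0$. It has non-zero components in which that point and the hole have joint color $c-1$ and $c+1$. The eigenvalues of $x$ on these have ratio $t^{c+1}\neq1$. This proves the claim.

Since $N'$ is normal in $B$, it is not scalar on any block. Let $N_j$ be the kernel of $N$ on the $j$-th block, where $j$ runs over the blocks for all $0<c<k$ and all $e$. By (A2), $N_jN'$ has finite index in $N$. So the image of $N_j$ has finite index in $\Lambda$. An iterated commutator of the $N_j$ is trivial on all the blocks. By (A2), $Y$ is good for its image $\Lambda_i$ in $\Lambda$.
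\end{proof}

Let $v_0\in V$ be the vector given by the following trivial tangle in the handlebody: the points of $D$ are joined in adjacent pairs, and the other $\lambda$ points are joined to $p_0$ through the Jones--Wenzl projector. The subspace on which $D$ has color $0$ and every $\alpha_i$ has color $0$ or $k$ is $Y\tensor\C^{2^g}$, and it contains $v_0$. On it the $Z_{\alpha_i}$ are scalar, while the $Z_{\beta_i}$ act on $\C^{2^g}$ by the regular representation.

Choose $\chi$ so that the projection $v_\chi$ of $v_0$ to $V_\chi$ is non-zero. Then $V_\chi$ meets $Y\tensor\C^{2^g}$ in one copy of $Y$, which contains $v_\chi$. Take an iterated commutator, over $i$, of the groups provided by Lemma \ref{handle}. By (A2) it shows that this copy of $Y$ is good for the action of $\mn$ on $V_\chi$.

\subsection{Rationality}
\begin{lemma}\label{rational}
The $K$-span of $\mn v_\chi$ is, after rescaling, a $K$-form of its complex span $V'$. The $\mo$-span of $\mn v_\chi$ is a lattice in it.
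\end{lemma}
\begin{proof}
It suffices to show that the numbers $\ip{Zbv_0}{v_0}/\ip{v_0}{v_0}$ lie in a fixed fractional ideal of $K$. Here $b\in\mn$, and $Z$ is a product of the $Z_{\beta_i}$.

The bracket of a framed link in $S^3$, with colors $a_i$ and linking matrix $(\ell_{ij})$, lies in $A^e\mo$, where
\begin{equation}\label{degree}
e=3\sum_{i,j}a_ia_j\ell_{ij}+2\sum_ia_i \pmod 4 .
\end{equation}
When all colors are $1$, this is the usual parity property of the Jones polynomial. The general case follows by writing each color as a Chebyshev cable.

Up to a constant, $\ip{Zbv_0}{v_0}$ is the evaluation of a diagram in the double of the handlebody. To compute it in $S^3$, we add a $0$-framed unlink of $g$ components and sum over their colors $a$, each weighted by its quantum dimension, which lies in $A^{2a}\mo$. Expand the projector as a fixed $K$-linear combination of terms $A^{-w(\beta)}\beta$, where $\beta\in B_\lambda$ has exponent sum $w(\beta)$.

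The braid $b$ is a product of conjugates of pure braids whose linking numbers all vanish. So it changes neither the components nor the linking matrix of any term, and we may compute \eqref{degree} with $b=1$. The components of even color $k$ contribute $0$. An added component of color $a$ contributes $2a$, which cancels against its weight. The closure of $\beta$ has $\lambda+w(\beta)$ components modulo $2$, so together with its factor $A^{-w(\beta)}$ it contributes $2\lambda$. The remaining $n_1/2$ circles contribute $n_1$. Thus all terms lie in $A^{2\lambda+n_1}$ times a fixed fractional ideal of $K$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $U\subset V'$ be a maximal good subspace containing $Y$, for the action of $\mn$ on $V_\chi$. By Proposition \ref{three} and Section \ref{eigen}, the $\mb$-translates of $U$ are pairwise equal or orthogonal. We show that $U=V_\chi$.

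First, the translates span $V$. Moving a point of $D$ around $\alpha_i$ multiplies $v_0$ by a scalar and changes the sign of $Z_{\beta_i}$. So the span contains all the projections of $v_0$, and hence $v_0$ itself. View the handlebody as a thickened planar surface. Then $V$ is spanned by diagrams without crossings, made of arcs and loops. The arcs can be pushed into $X$ and then shortened to the arcs of $v_0$ by an element of $\mb$. A loop can be created from one of the pairs in $v_0$: move one of its ends around the loop, and apply the Temperley--Lieb generator of the pair, which is a multiple of $\sigma-1$. So the $\mb$-translates of $v_0$ span $V$.

Second, there are at most $4^g$ translates. By Proposition \ref{three} the half twists fix every translate. So $\mb$ permutes them through its quotient by the half twists, which is $H_1(X,\Z)$. Moving both points of a pair of color $0$ around a loop fixes the line of $v_\chi$, and so fixes $U$. Hence the action factors through $H_1(X,\Z/2)$.

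Each of the $4^g$ summands of $V$ is a sum of translates. So each is a single translate, and $U=V'=V_\chi$. By Lemma \ref{rational}, $\mn$ therefore acts on $V_\chi$ as an arithmetic subgroup of $\SU(U_K)$.

An element of $\Gamma_\chi$ normalizes this group. So it preserves the order that the group spans over $\mo$ in $\operatorname{End}_K(U_K)$, and it commutes with taking adjoints. The automorphisms with these two properties form an arithmetic subgroup of $\PU(U_K)$. Thus $\Gamma_\chi$ lies between two arithmetic groups, and is arithmetic. It is cocompact because the form is definite at one place, and hence anisotropic over $F$. It has higher rank because $U_K$ contains a subspace of signature $(5,5)$ at another place. The same conclusions hold for the other summands, by transitivity. \qed

\subsection{Proof of Corollary \ref{onepoint}}
The loops of $p_1$ that preserve $V_\chi$ form a normal subgroup of a finite index subgroup of the stabilizer of $V_\chi$. The loop of $p_1$ around a neighboring point of color $1$ is not scalar on $V_\chi$, since we may choose $D$ to contain both points and restrict to $Y$. Now apply (A2). \qed

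\appendix
\section{Generalities on arithmetic unitary groups}
Let $\mn$ be a group of isometries of a Hermitian $K$-space that is definite at one place. In the two lemmas below all subspaces are $K$-subspaces; they are automatically non-degenerate. Call a subspace \emph{large} if at some place it has signature $(p,q)$ with $p,q\geq2$. Note that a subspace of a good subspace is good.

\begin{lemma}\label{hyper}
Let $U_1\neq U_2$ be good hyperplanes in a subspace $U$. If $U_0=U_1\cap U_2$ is large, then $U$ is good.
\end{lemma}
\begin{proof}
Let $e$ and $f$ span the orthogonal complements of $U_1$ and $U_2$ in $U$. Then $U=U_0\oplus P$, with $P=Ke+Kf$. Write $x_i$ for the orthogonal projection of $x$ to $U_i$. Choose a lattice $L=L_0\oplus\mo e\oplus\mo f$ with $L_0\subset U_0$. By (A3) there is a principal congruence subgroup $\Delta\subset\SU(L)$ such that $\Gamma_i=\Delta\cap\SU(U_i)$ lies in $\mn$ for $i=1,2$.

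Choose a finite set $S$ of primes of $F$ containing those that divide the level of $\Delta$. We require that outside $S$ the extension $K/F$ is unramified, $L$ is unimodular, and $\ip ee$ and $\ip ff$ are units. The \emph{content} of a vector is the ideal generated by its coordinates, considered outside $S$. The vector is \emph{primitive} if this is the unit ideal. For example $e_2$ and $f_1$ are primitive.

Let $v_0$ be a place at which $U_0$ is large, and let $\Sigma$ consist of $S$ and the other real places. Let $\mk$ and $\mk_i$ be the closures of $\Delta$ and $\Gamma_i$ in the products over $\Sigma$ of the local groups of $\SU(U)$ and $\SU(U_i)$. By (A1) these closures are open, and each is the product of a connected group and a profinite group.

At a prime outside $S$, a unimodular lattice of rank at least four has primitive vectors of every integral norm, and its special unitary group is transitive on those of a given norm. We use two consequences.
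\begin{enumerate}
\item[(a)] Let $x,y\in U_i$ be non-zero, with the same norm and the same content, and suppose that $y\in\mk_ix$. Then $y\in\Gamma_ix$.
\item[(b)] Let $a\in F^\times$, and let $\mathfrak c$ be an ideal such that $\mathfrak c\bar{\mathfrak c}$ divides $a$ outside $S$. Then any family of local vectors of norm $a$ in $U_0$, at the places of $\Sigma$, can be approximated by a vector in $U_0$ of norm $a$ and content $\mathfrak c$.
\end{enumerate}
For (a), Witt's theorem gives a rational element taking $x$ to $y$, and strong approximation in the stabilizer of $x$ corrects it to an element of $\Gamma_i$. For (b), the Hasse principle gives a vector of norm $a$, and we move it by strong approximation in $\SU(U_0)$.

The map $(h_1,h_2)\mapsto h_1h_2e$, from $\SU(U_1)\times\SU(U_2)$ to the sphere through $e$, is dominant. Indeed the general orbits of $\SU(U_1)$ on the sphere are the level sets of $\ip{\cdot}{e}$, and $h_2\mapsto\ip{h_2e}{e}$ is dominant. So there is a non-empty open set $\Omega$, in the product of the local spheres over $\Sigma$, whose points have the form $h_1h_2e$ with $h_i\in\mk_i$. We may also require that $(h_1h_2e)_0$ and $(h_2e)_0$ have non-zero norm at every place of $\Sigma$.

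Let $\Gamma$ be generated by $\Gamma_1$ and $\Gamma_2$. We claim that every $x\in\Delta e\cap\Omega$ lies in $\Gamma e$.

We first make $x_1$ primitive. Let $\mathfrak c$ be the content of $x_2$. By (b) we can replace $x_0$ by a nearby vector with the same norm and with content $\mathfrak c$. This does not change the content of $x_2$. The orbits of $\mk_2$ are open in spheres, so by (a) the new $x$ is in the $\Gamma_2$-orbit of the old one. It still lies in $\Omega$. At a prime not dividing $\mathfrak c$, the vector $x_0$ is primitive. Modulo a prime dividing $\mathfrak c$, the primitive vector $x$ is a non-zero multiple of $f$. So $x_1$ is primitive in both cases.

Write $x=h_1h_2e$. The $P$-component of $h_2e$ is the rational vector $\xi$ determined by
$$\ip{\xi}{e}=\ip xe,\qquad\ip{\xi}{f}=\ip ef .$$
It is integral outside $S$. By (b) there is a primitive $y_0\in U_0$ of norm $\ip ee-\ip\xi\xi$ that is close to $(h_2e)_0$. Put $y=y_0+\xi$. Applying (a) to $y_1$ and $x_1$ gives $y\in\Gamma_1x$. Applying it to $y_2$ and $e_2$ gives $y\in\Gamma_2e$. This proves the claim.

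The stabilizer of $e$ in $\Delta$ is $\Gamma_1$. So $\Gamma$ contains every element of $\Delta$ that lies in a certain non-empty open subset of $\mk$. As $\Delta$ is dense in $\mk$, the closure $\bar\Gamma$ is an open subgroup, and $\Gamma=\Delta\cap\bar\Gamma$. Open subgroups of $\mk$ have finite index, so $\Gamma$ has finite index in $\Delta$.
\end{proof}

\begin{lemma}\label{sum}
If $U$ and $U'$ are good and $U\cap U'$ is large, then $U+U'$ is good.
\end{lemma}
\begin{proof}
Adding the vectors of $U'$ one at a time, we reduce to showing that $U+Kx$ is good for $x\in U'-U$. Choose a flag $U\cap U'=U^0\subset U^1\subset\dots\subset U^r=U$ with one dimensional steps. The space $U^0+Kx$ is good. If $U^i+Kx$ is good, then Lemma \ref{hyper}, applied to it and $U^{i+1}$, shows that $U^{i+1}+Kx$ is good.
\end{proof}

\begin{proof}[Proof of Proposition \ref{three}]
The space $\gamma U$ is good, with $K$-form $\gamma U_K$. Suppose that it is neither equal nor orthogonal to $U$. Then some $x\in\gamma U_K$ lies neither in $U$ nor in $U^\perp$. Choose a three dimensional subspace $Q_K\subset\gamma U_K$ that contains $x$ and is indefinite at some place. Let $Q$ be its complex span. By (A1), the elements of $\mn$ that are trivial on $Q^\perp$ contain a Zariski dense subgroup of $\SL(Q)$.

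Let $h$ be such an element. Then $hU$ is a good subspace of $V'$. The intersection $U\cap hU$ is defined over $K$ and has codimension at most three in $U$, so it is large. By Lemma \ref{sum} and maximality, $hU=U$. Hence $U$ is stable under $\SL(Q)$. This forces $Q\subset U$ or $Q\perp U$, contrary to the choice of $x$.

For the last assertion, note that the spaces $\gamma^iU$ are pairwise equal or orthogonal. If there are $r>1$ of them, the spectrum of $\gamma$ on their sum is stable under multiplication by the $r$-th roots of unity. This is impossible for a subset of $\{1,\eta\}$, since $\eta\neq-1$.
\end{proof}

\end{document}
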